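\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{sublemma}{Lemma}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{parag}[theorem]{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
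\title{Non-rigid forms of affine three-space are trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over a field $\bk$ of characteristic zero, a form of $\bk^{[3]}$ that has a nonzero locally nilpotent derivation is a polynomial ring.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\bk$ be a field of characteristic zero, and let $\bk^{[n]}$ be the polynomial ring in $n$ variables. A $\bk$-algebra is a \textit{form} of $\bk^{[n]}$ if it becomes such a polynomial ring after an extension of the base field. The form is \textit{trivial} if it is isomorphic to $\bk^{[n]}$. An algebra is \textit{rigid} if its only locally nilpotent derivation is zero.

All forms of $\bk^{[2]}$ are trivial \cite{Kam75}. A form of $\bk^{[3]}$ is known to be trivial if it admits one of the following:
\begin{itemize}
\item a fixed point free locally nilpotent derivation \cite{DK09};
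\item an effective action of a reductive group of positive dimension \cite{KoR13};
\item a non-confluent action of a two-dimensional unipotent group \cite{GMM20};
\item a nonzero locally nilpotent derivation that annihilates a variable over the algebraic closure of $\bk$ \cite{DGL18};
\item two commuting nonzero locally nilpotent derivations with different kernels \cite{Dai18}.
\end{itemize}
Daigle \cite[Sec.~5]{Dai18} presents the last result as a step towards the open question whether non-rigidity alone suffices. We answer that question.

\begin{main}
Over a field $\bk$ of characteristic zero, every non-rigid form of $\bk^{[3]}$ is trivial.
\end{main}

The statement fails in positive characteristic \cite{Sah26}. The difficulty in characteristic zero comes from derivations that annihilate no variable. We connect an arbitrary derivation to a variable by a sequence of steps, all defined over $\bk$.

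Section \ref{S1} collects known facts. Section \ref{S2} studies \textit{seeds}: triples $(f,g,r)$ in $\C^{[3]}$ such that $\C[f,g]$ is the kernel of a locally nilpotent derivation and the Jacobian determinant of $f,g,r$ is a constant multiple of $fg$. Seeds can be mutated by Freudenburg's local slice construction \cite{Fre97}, whose relation with Danielewski surfaces is due to Daigle \cite{Dai04}.

The heart of the proof is that mutation can always simplify a seed (Cor.\ \ref{descent}). In Section \ref{S3} we use the minimal model program to join the degree function of a derivation to the ordinary degree by a finite chain of degree functions. In Section \ref{S4} we show that such a chain could never escape from a seed that cannot be simplified. Section \ref{S5} carries out the descent to $\bk$ and gives some consequences.

\subsection*{Notations}
Throughout, $B=\C[x,y,z]$ and $\omega=\dd x\wedge\dd y\wedge\dd z$. The Jacobian determinant of $a,b,c$ is written $\{a,b,c\}$. A \textit{kernel} of a domain is the kernel of a nonzero locally nilpotent derivation; if no domain is named, it is $B$. We write $a\sim b$ if $a\in\C^*b$, and $R_a$ for $R[1/a]$.

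\section{Preliminaries}\label{S1}

We refer to \cite{Fre17} for the general theory of locally nilpotent derivations.

\begin{parag}\label{dan}
Let $K$ be a field of characteristic zero. A \textit{presentation} of a two-dimensional $K$-domain $Y$ is a triple of generators $(f,r,h)$ with $fh=P(r)$, where $P$ is a polynomial of degree $d\ge1$. The number $d$ depends only on $Y$. The transformations
$$
(f,r,h)\mapsto(h,r,f),\qquad (f,r,h)\mapsto\big(f,\ r+fa(f),\ P(r+fa(f))/f\big),
$$
where $a$ is a polynomial over $K$, are called \textit{moves}. By \cite{Dai03}, the kernels of $Y$ are the rings $K[f_1]$, where $(f_1,r_1,h_1)$ is obtained from $(f,r,h)$ by moves. If $d\ge2$ and $(f',r',h')$ is a presentation with $K[f']=K[f]$, then $f'\in K^*f$ and $r'\in K^*r+K[f]$.
\end{parag}

\begin{parag}\label{facts}
We use the following facts about $B$.
\begin{enumerate}
\item[(i)] Every kernel $A$ is factorially closed and has the form $\C[f,g]$. The derivation $D=\{f,g,\cdot\}$ is irreducible and locally nilpotent, with kernel $A$ \cite[Ch.~5]{Fre17}. A \textit{local slice} for $A$ is an element $b$ with $Db\in A\setminus\{0\}$; it satisfies $B_{Db}=A_{Db}[b]$. The ideal $A\cap D(B)$ of $A$ is principal \cite{DK09}. We call a generator the \textit{plinth} of $A$.
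\item[(ii)] The map $(f,g):\C^3\to\C^2$ is surjective \cite{Bon02}. Each prime factor of the plinth defines a plane curve whose normalization is the affine line \cite[Thm~5.4(i)]{Kal04}.
\item[(iii)] If the intersection of two distinct kernels is not $\C$, it is a ring $\C[g]$. We then call $g$ a \textit{Danielewski polynomial}. It is a variable of every kernel containing it, and the $\C(g)$-algebra $Y_g=\C(g)\otimes_{\C[g]}B$ has a presentation \cite[Sec.~5]{Dai18}, \cite{Dai08}. We write $d(g)$ for the corresponding number $d$. If $d(g)=1$, then $Y_g=\C(g)^{[2]}$.
\end{enumerate}
\end{parag}

\begin{parag}\label{degs}
By a \textit{degree function} we mean the negative $v$ of a real quasi-monomial valuation of a three-dimensional function field over $\C$. We say that $v$ is \textit{monomial in} $b_1,b_2,b_3$ if its value on every polynomial in $b_1,b_2,b_3$ is the largest value of a term.

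For a rational $3$-form $\Omega$, let $v(\Omega)$ be the value of $\Omega/(\dlog z_1\wedge\dlog z_2\wedge\dlog z_3)$, where $z_1,z_2,z_3$ are any elements in which $v$ is monomial. It is standard that this is well defined, and that $v(\dlog b_1\wedge\dlog b_2\wedge\dlog b_3)\le0$, with equality exactly when $v$ is monomial in $b_1,b_2,b_3$. Thus
\begin{equation}\label{jac}
v(\{b_1,b_2,b_3\})+v(\omega)\le v(b_1)+v(b_2)+v(b_3),
\end{equation}
with the same condition for equality. The value $v(\omega)$ does not change when $v$ is extended to a finite extension field.

Call $v$ \textit{normalized} if it has rational values, $v\ge0$ on $B\setminus\{0\}$, and $v(\omega)=1$. Examples are $\frac13\deg$ and the degree function $\deg_D$ of a nonzero locally nilpotent derivation $D$.
\end{parag}

\section{Frames and seeds}\label{S2}

Whenever a polynomial $g$ is under consideration, we write $K=\C(g)$. An element of $B$ is \textit{primitive} if it is divisible by no $g-c$ with $c\in\C$.

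\begin{definition}\label{frame}
A \textit{frame at $g$} is a pair $(f,r)$ in $B$ such that $\C[f,g]$ is a kernel and $\{f,g,r\}=\mu f$ with $\mu\in\C[g]\setminus\{0\}$. We call $\mu$ its \textit{multiplier}.

The derivation $D=\{f,g,\cdot\}$ is nonzero modulo $f$, where it annihilates $g$ and $r$. So there is an irreducible polynomial $P$, involving $r$, such that
$$
h=P(g,r)/f\in B.
$$
The \textit{order} of the frame is the ring $O=\C[g,f,r,h]$.

Since $Dh=\mu\,\partial P/\partial r\notin fB$, the map $O_\mu/(f)\to B_\mu/(f)$ is injective. As $O_{f\mu}=B_{f\mu}$, it follows that $O_\mu=B_\mu$. In particular, $g$ is a Danielewski polynomial, $(f,r,h)$ is a presentation of $Y_g$, and $d(g)=\deg_rP$. The bracket $\mu^{-1}\{g,\cdot,\cdot\}$ preserves $O$. Moves with coefficients in $\C[g]$ preserve $O$ and $P$, and change $\{f,g,r\}/f$ at most by a sign.
\end{definition}

The next lemma is close to \cite[Prop.~3.2]{Kal04}. Its proof is in the spirit of \cite{Bon02}.

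\begin{lemma}\label{oneplace}
The curve $P=0$ has one place at infinity, so $P$ may be taken monic in $r$.

If $\mu\sim g$, let $Q(f,r)$ be the polynomial of the frame $(g,r)$ at $f$. Then $P(0,r)$ and $Q(0,r)$ are powers of one linear polynomial.
\end{lemma}

\begin{proof}
The second de Rham cohomology of $B_{f\mu}=\C[f^{\pm1},g,\mu^{-1},r]$ is spanned by the forms $\eta_c=\dlog f\wedge\dlog(g-c)$, where $\mu(c)=0$. Let $\eta$ be a $2$-form with logarithmic poles along $f\mu=0$ such that $\dd\eta$ is regular on $\C^3$. Subtracting a polynomial form makes $\eta$ closed. Hence there are constants $\lambda_c$ such that the residues of $\eta-\sum\lambda_c\eta_c$ are exact in the function fields of the components of $f\mu=0$.

Take $\eta=\dlog f\wedge\theta$, where $\theta$ is a polynomial $1$-form in $g,r$. Since $\dlog f$ is not exact on the surface $g=c$, all $\lambda_c$ vanish. So $\theta$ is exact on the surface $f=0$, and therefore has no residues on the curve $P=0$. If that curve had two places at infinity, Riemann--Roch would give a regular form on its normalization with a nonzero residue at infinity and with zeros of arbitrarily high order over the singular points. Such a form is induced by some $\theta$, a contradiction.

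If $\mu\sim g$, take $\eta=r\eta_0$. Then $(r-\lambda_0)\dlog g$ has no residues on $P=0$, so $r=\lambda_0$ at every zero of $g$ on this curve. The same argument applies to $Q=0$.
\end{proof}

\begin{lemma}\label{prim}
Suppose that $d(g)\ge2$. Let $(f,r,h)$ be a presentation of $Y_g$, with $f\in B$ primitive. Then $\C[f,g]$ is a kernel, and its plinth lies in $\C[g]f$. In particular, $f$ takes every value on each surface $g=c$, and $(f,r)$ is a frame if $r\in B$. Every kernel containing $g$ arises in this way.
\end{lemma}

\begin{proof}
The kernel $B\cap K[f]$ has the form $\C[f_1,g]$, and $f=a(g)f_1+a'(g)$ with $a,a'$ coprime. As $d(g)\ge2$, the plinth generates the ideal $(f)$ of $K[f]$. So $f$ is a prime factor of the plinth, and \ref{facts}(ii) forces $a$ to be constant. The rest follows from \ref{dan} and \ref{facts}(ii).
\end{proof}

\begin{parag}\label{red}
Suppose that $d=d(g)\ge2$. A frame is \textit{reducible at $c\in\C$} if moves with coefficients in $\C$ turn $(f,r,h)$ into a triple $(f_1,r_1,h_1)$ with $f_1\in(g-c)B$. In that case $r_1-c'\in(g-c)B$ for some $c'\in\C$. The primitive part of $f_1$, together with $(r_1-c')/(g-c)$, is then a frame with multiplier $\pm\mu/(g-c)$. The polynomial of this new frame is also monic, which implies $P(c,r)=(r-c')^d$.

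A frame is \textit{minimal} if it is reducible at no $c$. A frame with least $\deg\mu$ is minimal.
\end{parag}

The following lemma adapts an idea of Sathaye \cite{Sat83}.

\begin{lemma}\label{contain}
Suppose that $d(g)\ge2$, and let $O$ be the order of a minimal frame at $g$. Let $b\in B$. Assume either that $b$ and $g$ lie in a common kernel, or that $(f',b,h')$ is a presentation of $K'\otimes_KY_g$ for some finite extension $K'/K$. Then $b\in O$.
\end{lemma}

\begin{proof}
Suppose not. Then $b\notin\Lambda\otimes O$, where $\Lambda$ is the local ring of $\C[g]$ at some $g-c$. Let $\bar O=O/(g-c)$, and let $\pp$ be the kernel of the map $\bar O\to B/(g-c)$. For some $i\ge1$, the element $b_1=(g-c)^ib$ lies in $\Lambda\otimes O$ and has nonzero image $\bar b_1\in\pp$.

We claim that some nonconstant element of a kernel of $\bar O$ is zero or a unit modulo $\pp$. A nonzero locally nilpotent derivation of $Y_g$ can be scaled so that it preserves $\Lambda\otimes O$ and has nonzero reduction. So in the first case $\bar b_1$ is such an element.

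In the second case, replace $\Lambda$ by a discrete valuation ring of $K'$ above it; this does not change $\bar O$. Scale $f'$ and $h'$ so that they have nonzero reductions. The derivation $\delta=\mu^{-1}\{g,b_1,\cdot\}$ has nonzero reduction $\bar\delta$. It satisfies $\delta f'=\lambda f'$ and $\delta h'=-\lambda h'$ for some $\lambda\in\Lambda$, so it is diagonalizable with eigenvalues in $\Z\lambda$. If $\bar\lambda=0$, then $\bar\delta$ is locally nilpotent and we again take $\bar b_1$. Otherwise $\bar f'$ and $\bar h'$ are nonconstant elements of kernels. Their product is a polynomial in $\bar b_1$, hence is constant modulo $\pp$. This proves the claim.

By \ref{dan}, moves over $\C$ now produce an $f_1$ such that a nonconstant polynomial in $f_1$ is zero or a unit in $B/(g-c)$. Lemma \ref{prim} then forces $f_1\in(g-c)B$, contrary to minimality.
\end{proof}

\begin{parag}\label{maxorder}
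Thus the order of a minimal frame contains every frame $(f',r')$ at $g$. Its multiplier $\mu$ divides that of $(f',r')$, because $\mu^{-1}\{f',g,r'\}\in O$ and $f'$ is primitive. So all minimal frames have the same order $O(g)$ and, up to a constant, the same multiplier $\mu_g$. A frame is minimal if and only if its multiplier is $\sim\mu_g$.
\end{parag}

\begin{definition}\label{seed}
A \textit{seed} is a triple $(f,g,r)$ such that $\C[f,g]$ is a kernel, $\{f,g,r\}\sim fg$, and $P(0,r)$ and $Q(0,r)$ are powers of $r$. By Lemma \ref{oneplace}, the last condition can be arranged by adding a constant to $r$. Put
$$
n=\deg_rQ=d(f),\quad p=\deg_fQ,\qquad d=\deg_rP=d(g),\quad q=\deg_gP.
$$
The seed is \textit{proper} if $n,d\ge2$. In that case $p,q\ge1$, and $n,p$ are the pole orders of $f,r$ at the place at infinity of $Q=0$.

There are three \textit{operations} on proper seeds:
\begin{itemize}
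\item the interchange of $f$ and $g$;
\item the \textit{shift} $r\mapsto r+fa(f)$, with $a$ a polynomial over $\C$;
\item the \textit{mutation} $f\mapsto h$.
\end{itemize}
Here $h$ is primitive, since $B_g=O_g$ and $fh\equiv r^d\not\equiv0$ modulo $g$. So $(h,g,r)$ is a seed by Lemma \ref{prim}.

Shifts and mutations leave $P$ unchanged. Their effect on $Q$ depends only on $Q$, $d$ and $a$: a mutation replaces the function $f$ on $Q=0$ by $r^d/f$. Hence a mutation preserves $p$ and replaces $n$ by
\begin{equation}\label{mut}
n'=dp-n.
\end{equation}
In particular, all operations preserve $\gcd(n,d)$.

Two seeds are \textit{similar} if their polynomials $P$ agree up to rescaling the variables, and likewise their polynomials $Q$. Operations on one seed are then matched by operations on the other that give a similar result.
\end{definition}

\begin{lemma}\label{similar}
Suppose that $d(g)\ge2$ and $\mu_g\sim g$. Then every seed $(f,g,r)$ is proper. Given another seed $(f',g,r')$, operations turn $(f,g,r)$ into a seed similar to it.
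\end{lemma}

\begin{proof}
If $n=1$, a shift makes $r$, and hence $h$, divisible by $g$. This contradicts minimality.

Both seeds give presentations of $O(g)/(g)$. By \ref{dan}, after shifts and mutations we may assume that $f,r$ are proportional to $f',r'$ modulo $g$. Then $Q$ and $Q'$ agree up to rescaling.

By \ref{dan} over $K$, the polynomial $P'(g,r)$ is proportional to $P(g,\lambda r+e)$ for some $\lambda,e\in K$. Comparing multipliers shows that $\lambda\in\C^*$. Comparing coefficients of $r^{d-1}$ shows that $e\in g\C[g]$. A shift by an element of $g\C[g]$ completes the proof.
\end{proof}

\section{A chain of degree functions}\label{S3}

Call a normalized degree function $w$ \textit{special} if the graded ring $\gr_wB$ is finitely generated, normal and Gorenstein, has rational singularities, and is $\C$ in degree zero.

\begin{lemma}\label{H2}
Let $w$ be special, and let $X^\circ$ be the smooth locus of $\Spec\gr_wB$. Then $H_2(X^\circ,\Z)=0$. Consequently, the complement of a dense Zariski open subset $U$ of $X^\circ$ contains at most $b_1(U)$ prime divisors.
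\end{lemma}

\begin{proof}
Embed $\C^3$ in an affine space by lifts of homogeneous generators of $\gr_wB$. Weighted scaling gives a flat family with $X_t\cong\C^3$ for $t\ne0$ and $X_0=\Spec\gr_wB$. For small $t\neq0$, the part of $X_t$ in the unit ball is a compact contractible manifold. So its boundary $M$ is a homology $5$-sphere.

Away from the vertex, $X_0$ is singular along finitely many $\C^*$-orbits, with Du Val singularities transversally. By Ehresmann's theorem, $M$ is therefore a union $M_1\cup M_2$ along a common boundary, where $M_1$ is homotopy equivalent to $X^\circ$ and $M_2$ is a disjoint union of bundles over circles. The fibres of these bundles are Milnor fibres of Du Val singularities.

These fibres are simply connected, and their boundaries are rational homology spheres. Hence $H^2(M_2)$ is torsion free and $H_2(\partial M_2)$ is finite. Now $H_2(M_1)$ is a quotient of $H_2(\partial M_2)$ by Mayer--Vietoris, and is isomorphic to $H^2(M_2)$ by Alexander duality. So it is zero. The last assertion follows from the Gysin sequence.
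\end{proof}

\begin{lemma}\label{torus}
Let $R=\gr_wB$, with $w$ special. Suppose that its grading is refined by an effective $\Z^2$-grading whose field of fractions of weight zero is $\C(\PP^1)$. Let $\kappa$ be the weight of a generator $\bar\omega$ of the canonical module. Assume that $\kappa$ is a nonnegative combination of weights occurring in kernels of nonzero homogeneous locally nilpotent derivations. Then $R$ has an element of weight $\kappa$ that lies in no kernel.
\end{lemma}

\begin{proof}
An invariant prime divisor of $\Spec R$ either dominates $\PP^1$ or lies over a point of $\PP^1$ with some multiplicity. There is a divisor over every point, because $R_0=\C$. Apply Lemma \ref{H2} to an open subset $(\C^*)^2\times(\PP^1\setminus J)$ with $J$ finite. It shows that, besides one divisor over each point, there is \textit{at most one further invariant divisor}.

Choose a coordinate $\zeta$ on $\PP^1$, and homogeneous fractions $\chi_1,\chi_2$ whose weights form a basis of $\Z^2$. Put
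$$
b_\zeta=\bar\omega\,/\,(\dlog\chi_1\wedge\dlog\chi_2\wedge\dlog\zeta).
$$
This fraction has weight $\kappa$. Its order is $1$ along invariant divisors that dominate $\PP^1$ or lie over $0$ or $\infty$. Its order is $1-m$ along a divisor of multiplicity $m$ over any other point. So if at most two points carry a multiple divisor, we can choose $\zeta$ with $b_\zeta\in R$. For every nonzero locally nilpotent derivation $\partial$ of $R$, paragraph \ref{degs} then gives $\deg_\partial b_\zeta\ge\deg_\partial\bar\omega=1$, as required.

Suppose instead that three points carry multiple divisors. Let $\partial\ne0$ be homogeneous and locally nilpotent, with kernel $C$. Write $R_a=C_a[s]$ with $a,s$ homogeneous.

If $\partial\zeta=0$, the divisor $E=\{s=0\}$ dominates $\PP^1$. On homogeneous fractions, $\rho=\ord_E$ is a linear function of the weight. It vanishes on the weights of $C$, and $\rho(\kappa)=1$.

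If $\partial\zeta\ne0$, then $C$ has no nonconstant fractions of weight zero. We may then assume that $C_a$ is a Laurent polynomial ring and that $\zeta=us^j$ with $u$ a unit of $C_a$. Over each $c\ne0,\infty$ there is thus a divisor $E'$ of multiplicity one along which no nonzero homogeneous element of $C$ vanishes. For some such $c$ there is also a divisor $E$ of multiplicity $m\ge2$. Then $\rho=\ord_{E'}-\frac1m\ord_E$ is a linear function of the weight. It is $\le0$ on the weights of $C$, and $\rho(\kappa)=1-\frac1m>0$.

Since there is at most one further divisor, only one of these two cases can occur, and $\rho$ does not depend on $\partial$. This contradicts the assumption on $\kappa$.
\end{proof}

The proof of the next result follows the approach of Hacon and McKernan to the Sarkisov program \cite{HM13}. The degeneration in Step 3 is of the kind used by Xu and Zhuang \cite{XZ22}, and we study it through the Cox ring, as in \cite{KO15}.

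\begin{proposition}\label{chain}
Let $D$ be a nonzero locally nilpotent derivation of $B$. There is a finite sequence of normalized degree functions, beginning with $\deg_D$ and ending with $\frac13\deg$, with the following property. For consecutive terms $v,v'$, there is an element $b\in B$, lying in no kernel, such that $v(b)\le1$, $v'(b)\le1$, and one of the following holds.
\begin{enumerate}
\item[(I)] There is a Danielewski polynomial $g$ with $v(g)=v'(g)=0$, and $b$ is the middle term of a presentation of $Y_g$.
\item[(II)] The function $v$ is a pointwise limit of special degree functions $w$ satisfying $w(b)\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use three results of \cite{BCHM10}. Let $(V,\Delta)$ be a smooth projective pair with simple normal crossings, and let $H$ be ample.
\begin{itemize}
\item The pseudoeffective cone is rational polyhedral near $K_V+\Delta+H$.
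\item If $H$ is a general rational divisor and $K_V+\Delta+H$ is pseudoeffective, the minimal model program gives a $\Q$-factorial dlt model on which this divisor is semiample.
\item Multisection rings of varieties of Fano type are finitely generated.
\end{itemize}

\smallskip\noindent\textit{Step 1: a sequence of facets.}
Choose a smooth projective compactification $V$ of $\C^3$ whose boundary $\Delta=\sum\Delta_i$ has simple normal crossings and connected intersections. We require that $V$ map to $\PP^3\supset\C^3$ and to $\PP^2\supset\Spec(\ker D)$.

The $\Delta_i$ form a basis of $\Cl(V)$, and we write classes in this basis. Then $K_V+\Delta=-\kappa$, where $\kappa_i$ is the value on $\omega$ of the degree function $-\ord_{\Delta_i}$. Let $\cE$ be the pseudoeffective cone. Let $H_0$ and $H_1$ be the pullbacks of the hyperplane classes of $\PP^3$ and $\PP^2$. Their general sections are an affine linear polynomial $\ell_0$ and an element $\ell_1$ of $\ker D$. Each of $\ell_0,\ell_1$ lies in a kernel.

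The degree functions $\deg$ and $\deg_D$ correspond to components of $\Delta$. The two corresponding coordinates are nonnegative on $\cE$, and each defines a facet. The class $-\kappa+3H_0$ is interior to the first facet, since all its other coordinates are positive. Let $H_2=H_0/\deg_D(\ell_0)+mH_1$ with $m\gg0$. Then $-\kappa+H_2$ is interior to the second facet, since no other component of $\Delta$ dominates $\PP^2$.

Take a small general ample class $\varepsilon$, and put $H(t)=(1-t)H_2+3tH_0+\varepsilon$ for $0\le t\le1$. Let $L(t)$ be the point at which the ray $-\kappa+\mathbb R_{>0}H(t)$ enters $\cE$. This path joins our two facets. As $\varepsilon$ is general, it avoids the faces of codimension at least three. It therefore gives a finite sequence of facets, consecutive ones sharing a face of codimension two that meets the path.

All coordinates of $H_0$ and $H_2$ are positive. So, by compactness, we can take $\varepsilon$ so small that the following holds for every nonempty set $I$ of indices:
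\begin{equation}\label{cone}
\text{if $L(t)|_I=0$ for some $t$, then $\kappa|_I\in\mathbb R_{\ge0}H_0|_I+\mathbb R_{\ge0}H_1|_I$.}
\end{equation}

\smallskip\noindent\textit{Step 2: the model attached to two consecutive facets.}
Let $\Phi$ be their common face. Choose a rational point $L=K_V+\Delta+H$ in its relative interior, with $H$ ample. Let $V\dashrightarrow Z'$ be a minimal model of $L$, and let $Z'\to T$ be the associated contraction. Let $Z$ be its generic fibre, a variety over $F=\C(T)$. Let $I$ index the components of $\Delta$ that survive on $Z$, and let $\Delta_Z$ be their sum.

The map $V\dashrightarrow Z'$ is an isomorphism at the generic points of the strata of $\Delta_Z$, so these strata are not contained in the augmented base locus of the transform of $H$. Hence there are effective $\Q$-divisors $G,G'$, with $G'$ ample, such that $(Z,\Delta_Z+G+G')$ is dlt with reduced part $\Delta_Z$ and
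$$
K_Z+\Delta_Z+G+G'\sim_\Q0.
$$
In particular, $Z$ is of Fano type.

The restriction $\Cl(V)_{\mathbb R}\to\Cl(Z)_{\mathbb R}$ is surjective. It sends $\cE$ into a pointed cone and $L$ to zero, so it annihilates $\Phi$. Its kernel is spanned by contracted and vertical divisors. These lie in $\Phi$, because a small multiple of each can be subtracted from $L$ without leaving $\cE$. So $\Cl(Z)$ has rank two.

The inward normals $\alpha,\alpha'$ of the two facets are therefore supported on $I$. They have nonnegative entries, and $\alpha+\alpha'$ has positive entries on $I$. Since $\alpha\cdot\kappa=\alpha\cdot H>0$, we may scale them so that $\alpha\cdot\kappa=\alpha'\cdot\kappa=1$. From now on all vectors are restricted to $I$.

\smallskip\noindent\textit{Step 3: a degeneration.}
The ring $B'=\Gamma(Z\setminus\Delta_Z,\mathcal O)$ is obtained from $B$ by inverting the primes that are contracted or vertical. Put
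$$
\cR=\bigoplus_{m\in\Z^I}H^0\Big(Z,\sum m_i\Delta_i\Big),\qquad R=\cR/(s_i:i\in I),
$$
where $s_i$ is the canonical section of $\Delta_i$. The ring $\cR$ is finitely generated. It is factorial, since the $s_i$ are prime and inverting them gives a Laurent polynomial ring over $B'$.

Pull $\Delta_Z+G+G'$ back to $\Spec\cR$. The resulting pair is defined by a pluricanonical form on $Z$, multiplied by a power of the invariant volume form of the torus. So the log discrepancy of a torus-invariant valuation equals that of its restriction to $Z$, and the pair is log canonical.

Off the pullback of the ample divisor $G'$, the scheme $\Spec\cR$ maps to $Z$, and it is a torus bundle over the smooth locus of $Z$. It follows that $\Spec\cR$ is klt, and that the log canonical centres of $(\Spec\cR,\sum\operatorname{div}s_i)$ are the closures of the preimages of the generic points of the strata of $\Delta_Z$.

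Intersections of log canonical centres are unions of such centres, and minimal centres are normal with rational singularities \cite{Kaw97,Kaw98}. The grading of $\cR$ by $\alpha+\alpha'$ is nonnegative, so all centres contain its fixed locus. Hence $W=\bigcap_{i\in I}\Delta_i\subseteq Z$ is nonempty and irreducible, and $\Spec R$ is supported on the corresponding minimal centre.

The ring $\cR$ is Cohen--Macaulay and factorial, hence Gorenstein, and $R$ is a generically reduced complete intersection in it. So $R$ is a normal Gorenstein domain with rational singularities. By adjunction, its canonical module has a generator of weight $\kappa$.

\smallskip\noindent\textit{Step 4: the degree functions.}
For $\beta$ in the segment $[\alpha,\alpha']$, let $v_\beta$ be the monomial degree function at $W$ that gives a local equation of $\Delta_i$ the value $-\beta_i$. Computing on $V$, we see that $v_\beta$ depends only on $\beta$, and that $v_\beta(\omega)=1$.

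An element of $\cR_m$ with zero image in $R$ is a sum of multiples of the $s_i$. Moreover, $\cR_m=0$ unless $\alpha\cdot m\ge0$ and $\alpha'\cdot m\ge0$. By induction on $(\alpha+\alpha')\cdot m$, each nonzero element of $B'$ is a finite sum $\sum b_m$ in which $b_m\in\cR_m$ has nonzero image in $R$. Its value under $v_\beta$ is $\max\beta\cdot m$.

Thus $v=v_\alpha$ and $v'=v_{\alpha'}$ are normalized. The required sequence consists of the degree functions attached in this way to the facets of Step 1.

\smallskip\noindent\textit{Step 5: the element $b$.}
We have $2\le|I|\le\dim Z\le3$.

Suppose first that $|I|=\dim Z$. Then $R$ is a Gorenstein toric $F$-algebra. Let $C$ be its part of degree zero for $\alpha+\alpha'$. This is a subring of $B'$ of transcendence degree one over $\C$: it is $F$ if $\dim Z=2$, and a Laurent polynomial ring over $\C$ if $\dim Z=3$. Hence $R=C[f,r,h]/(fh-r^d)$ for some $d\ge1$, with $r$ of weight $\kappa$.

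Lifts of $f,r,h$ generate $B'$ over $C$, and $fh-r^d$ is a sum of terms of lower degree. Absorb into $h$ and $f$ the terms divisible by $f$ or $h$, in decreasing order of degree. This gives a relation $fh=P(r)$.

So $B'$ has two kernels containing $C$. Since $B'$ is a proper localization of $B$, clearing denominators shows that $\operatorname{Frac}C=\C(g)$ for a Danielewski polynomial $g$. We have $v(g)=v'(g)=0$. Multiply $r$ by a nonzero polynomial in $g$ to obtain $b\in gB$. If $b$ lay in a kernel, that kernel would contain $g$. Its localization would contain $r$, and hence also $f$ and $h$, which is impossible. So (I) holds.

In the remaining case, $F=\C$, $|I|=2$ and $B'=B$. For $\beta$ in the open segment we have $\gr_{v_\beta}B=R$, so $v_\beta$ is special when $\beta$ is rational. The curve $W$ is rational by adjunction. Taking leading forms for an irrational $\beta$, we see that the leading form of an element of a kernel of $B$ is annihilated by a nonzero homogeneous locally nilpotent derivation of $R$.

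The leading forms of $\ell_0$ and $\ell_1$ have weights $H_0$ and $H_1$. The path meets $\Phi$, and $\alpha,\alpha'$ span $\mathbb R^I$, so the hypothesis of \eqref{cone} holds. Hence Lemma \ref{torus} applies. A lift $b\in\cR_\kappa$ of the element that it provides lies in no kernel and satisfies (II).
\end{proof}

\section{Reduction of seeds}\label{S4}

\begin{definition}
A \textit{trap} is a nonempty set $\cG$ of Danielewski polynomials such that each $g\in\cG$ satisfies the following: $d(g)\ge2$; $g$ divides $\mu_g$; and $f\in\cG$ for every seed $(f,g,r)$.
\end{definition}

\begin{theorem}\label{notrap}
There is no trap.
\end{theorem}

We need three lemmas for the proof. By \eqref{jac}, a normalized degree function $v$ is monomial in a seed $(f,g,r)$ if and only if $v(r)=1$. It is then monomial in all seeds obtained from that one by mutations and interchanges.

\begin{sublemma}\label{coprime}
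Let $w$ be special and monomial in a proper seed $(f,g,r)$. If $w(f)\le n/p$ and $w(g)\le d/q$, then $\gcd(n,d)=1$.
\end{sublemma}

\begin{proof}
Let $R=\gr_wB$ and $e=\gcd(n,d)$. Use the letters $f,g,r,h$ also for their leading forms. Then
$$
R_{fg}=\C[f^{\pm1},g^{\pm1},r],\qquad R_g=\C[g^{\pm1},f,r,h]/(fh-\bar P).
$$
By Lemma \ref{oneplace}, the leading form $\bar P$ is $r^d$ or a power of an irreducible binomial. So $f=0$ is a prime divisor of $\Spec R_g$. If $m$ is the order of $f$ along it, then $g^m$ is a $d$-th power in its function field. The corresponding statements hold for $g=0$ in $\Spec R_f$. By Lemma \ref{H2}, no other divisor lies outside $U=\Spec R_{fg}$.

The cup product of the Kummer classes of $f$ and $g$ in $H^2(U,\Z/e)$ thus has zero residues, and so extends to $X^\circ$. Its value on the torus $\{|f|=|g|=1,\ r=0\}$ generates $\Z/e$. This torus is null-homologous in $X^\circ$ by Lemma \ref{H2}. So $e=1$.
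\end{proof}

For the next two lemmas, fix a seed $(f,g,r)$ such that $\gcd(n,d)=1$ and \textit{all seeds obtained from it by operations are proper}. Define
$$
N(\alpha,\beta)=\alpha\beta-\alpha^2/p-\beta^2/q.
$$

\begin{sublemma}\label{numeric}
We have $pq\ge5$. If $\alpha,\beta$ are positive integers with $N(\alpha,\beta)\ge0$, then
$$
\max(\alpha d,\beta n)-\alpha n/p-\beta d/q>1.
$$
\end{sublemma}

\begin{proof}
We first show that $pq\ge5$ and $N(n,d)>1$. By \eqref{mut}, mutating $f$ or $g$ preserves $p$, $q$ and $N(n,d)$. So for this purpose we may assume that neither mutation lowers $n+d$. Then $\xi=n/(pd)$ and $\eta=d/(qn)$ are at most $\frac12$, and $\xi\eta=1/(pq)$. If $\xi=\frac12$, coprimality gives $d=2$ and $p=n$; similarly for $\eta$. They cannot both equal $\frac12$, so $pq\ge5$. This conclusion applies equally to every seed obtained by operations.

Next,
$$
N(n,d)=nd(1-\xi-\eta)\ge nd\Big(\frac12-\frac2{pq}\Big)\ge1.
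$$
The last inequality holds because $nd\ge6$, and because $nd\ge10$ when $pq=5$ (one of $n,d$ is then at least twice the other). If $N(n,d)=1$, then $pq\le6$ and, say, $\xi=\frac12$. So $p=n$ is odd, and a shift lowers $p$. The new seed has $pq\le4$, a contradiction.

Return to the given seed. As $pq(pq-4)$ is not a square, $N(\alpha,\beta)\ge1/(pq)$. Put $i=|\alpha d-\beta n|$, and let $S>0$ be the value of the bilinear form of $N$ on $(\alpha,\beta)$ and $(n,d)$. The expression to be bounded equals $S+i/2$, and
$$
S^2=N(\alpha,\beta)N(n,d)+\Big(\frac14-\frac1{pq}\Big)i^2.
$$
If $i\ge1$, this gives $S>\frac12$. If $i=0$, then $(\alpha,\beta)$ is an integer multiple of $(n,d)$, so $S\ge N(n,d)>1$.
\end{proof}

Mutating $f$ and $g$ alternately gives seeds $(f_j,f_{j+1},r)$ for $j\in\Z$, with $f_0=f$, $f_1=g$ and $f_{j-1}f_{j+1}=P_j(f_j,r)$. The next proof uses the combinatorics of cluster algebras of rank two \cite{SZ04}.

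\begin{sublemma}\label{small}
Let $v$ be normalized and monomial in $(f,g,r)$, with $v(f_j)>0$ for all $j$. Then there is an index $j$ such that $O(f_j)$ contains every $b\in B$ with $v(b)\le1$.
\end{sublemma}

\begin{proof}
Let $d_j=d(f_j)$ and $t_j=v(f_j)$. Let $e_j$ be $p$ for even $j$ and $q$ for odd $j$. By Lemma \ref{oneplace}, the Newton polygon of $P_j$ lies under the segment joining $f_j^{e_j}$ and $r^{d_j}$. So
$$
d_j+d_{j+2}=e_jd_{j+1},\qquad t_{j-1}+t_{j+1}=\max(d_j,e_jt_j).
$$
The numbers $u_j=t_j-d_j/e_j$ therefore satisfy $u_{j-1}+u_{j+1}=e_j\max(0,u_j)$.

We claim that the set $\{j:t_j\le1\}$ is contained in three consecutive indices. Whenever $t_{i+2}\ge t_i$, we have $e_{i+1}t_{i+1}\le2t_{i+2}$, and hence
$$
t_{i+3}\ge(e_i-2/e_{i+1})\,t_{i+2}>t_{i+1}.
$$
Suppose that $t_j\le1$. Then $t_{j+2}\ge d_{j+1}-1\ge1$, so by induction the displayed inequalities hold for all $i\ge j$. If $e_j\ge2$, then $e_j-2/e_{j+1}>1$. If $e_j=1$, this factor is at least $\frac35$, while $d_{j+1}=d_j+d_{j+2}\ge4$ gives $t_{j+2}\ge3$. In both cases $t_i>1$ for all $i\ge j+3$, which proves the claim.

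\smallskip\noindent\textit{Case 1: some $u_j\le0$.}
After renumbering, $u_0\le0$ and $u_1\le0$. Order the monomials of $\C[f^{\pm1},g^{\pm1},r]$ first by $v$, then by the exponent of $r$, and then lexicographically. The leading monomials of $P$ and $Q$ are $r^d$ and $r^n$.

Let $b\in B$. For $\alpha>0$, the coefficient of $f^{-\alpha}$ in $b$ is divisible by $P^\alpha$, by Def.\ \ref{frame}. The same holds for $g$ and $Q$. So the leading monomial $r^mf^{-\alpha}g^{-\beta}$ of $b$ satisfies
\begin{equation}\label{lead}
m\ge\max(0,\alpha d,\beta n).
\end{equation}

Put $\gamma_{-1}=(0,1)$, $\gamma_0=(-1,0)$, $\gamma_1=(0,-1)$ and $\gamma_2=(1,0)$. Extend the sequence by the rule $\gamma_{j-1}+\gamma_{j+1}=e_j\gamma_j$ for $j\ne0,1$. The $\gamma_j$ with $j\ne0,1$ are the positive real roots of a root system of rank two. Consecutive $\gamma_j$ form bases of $\Z^2$. The cones that they span contain every lattice point except those with $\alpha,\beta>0$ and $N(\alpha,\beta)\ge0$.

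Write $\gamma_j=(\alpha_j,\beta_j)$. By induction, the leading monomial of $f_j$ is $M_j=r^{m_j}f^{-\alpha_j}g^{-\beta_j}$, where $m_j=\alpha_jd$ for $j\ge1$ and $m_j=\beta_jn$ for $j\le0$. Indeed, for $j\neq0,1$ the recurrences give
$$
M_j^{e_j}/r^{d_j}=(r^n/f^p)^{e_j\alpha_j/p}\,(r^d/g^q)^{e_j\beta_j/q},
$$
which exceeds $1$ in our order. So $f_j^{e_j}$ is the dominant term of $P_j(f_j,r)$.

Now let $b\ne0$ satisfy $v(b)\le1$. By \eqref{lead} and Lemma \ref{numeric}, the vector $(\alpha,\beta)$ of its leading monomial lies in one of the above cones. By \eqref{lead} again, $b$ has the same leading monomial as a product of nonnegative powers of $r$, $f_j$ and $f_{j+1}$, for some $j$. Subtract a multiple of this product and repeat. By the claim, only finitely many such products have value at most $1$, and they all lie in one ring $O(f_j)=\C[f_{j-1},f_j,f_{j+1},r]$. This settles Case 1, in which we used only that $v$ is monomial, $v(r)=1$ and all $t_j>0$.

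\smallskip\noindent\textit{Case 2: all $u_j>0$.}
The $u_j$ have a common denominator, so we may renumber to make $u_0+u_1$ least. Then $qu_1\ge2u_0$ and $pu_0\ge2u_1$. Let $v^*$ be monomial in $f,g,r$ with values $n/p$, $d/q$, $1$. Case 1 applies to $v^*$, so it suffices to show that $v\ge v^*$ on $B$.

Suppose that $v(b)<v^*(b)$. Then every monomial $f^ig^lr^m$ of the $v^*$-leading form of $b$ satisfies $u_0i+u_1l<0$. Let $-\alpha$ and $-\beta$ be the least exponents of $f$ and $g$ in that form. We get $-u_0\alpha<u_1\beta$.

If $\alpha>0$, the coefficient of $f^{-\alpha}$ in that form is divisible by $\bar P^\alpha$, and $\bar P$ involves both $r^d$ and $g^q$. So some monomial has $i=-\alpha$ and $l\ge q\alpha-\beta$. This gives $u_0\alpha<u_1\beta$. Thus $u_0|\alpha|<u_1\beta$ in all cases. By symmetry $u_1|\beta|<u_0\alpha$, a contradiction.
\end{proof}

\begin{proof}[Proof of Thm \ref{notrap}]
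Let $\cG$ be a trap. We may assume that any two of its elements are joined by a sequence of seeds. All seeds $(f,g,r)$ with $g\in\cG$ are proper, and the set of these seeds is closed under operations. By Lemma \ref{similar}, they all have the same $\gcd(n,d)$.

Say that a normalized $v$ is \textit{trapped} if it is monomial in $f,g,r$ for some frame $(f,r)$ at some $g\in\cG$, where either $v(g)=0$ (\textit{first kind}) or $(f,g,r)$ is a seed (\textit{second kind}). In both cases $v(r)=1$.

\smallskip\noindent\textit{Step 1: let $b$ be a local slice for a kernel $A$ containing $g\in\cG$. Then every normalized $u$ with $u(b)\le1$ is trapped.}

By Lemma \ref{prim}, $A=\C[f,g]$ for a frame $(f,r)$ such that $\mu f$ is the plinth. Since $g\mid\mu$, we have $\{f,g,b\}=fge$, where $e\in A$ is divisible by $\mu/g$. By \eqref{jac}, $u(e)+1\le u(b)\le1$. So $u(e)=0$ and $u$ is monomial in $f,g,b$. There are four possibilities.
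\begin{itemize}
\item If $u(f)=u(g)=0$, then $u$ is also monomial in $f,g,r$.
\item If $u(g)=0<u(f)$, then $e\in\C[g]$, and $(f,b)$ is a frame at $g$.
\item If $u(f)=0<u(g)$, then $e\in\C[f]$. Hence $\mu\sim g$ and $f\in\cG$, and $(g,b)$ is a frame at $f$.
\item If $u(f),u(g)>0$, then $e$ is constant. So $(f,g,b)$ is a seed, after a constant is added to $b$.
\end{itemize}
Thus $u$ is trapped. It is of the first kind if it vanishes on a nonconstant element of $A$.

\smallskip
Apply Prop.\ \ref{chain} to a derivation $D$ whose kernel meets $\cG$. Then $\deg_D$ is trapped of the first kind. Consider consecutive terms $v,v'$ of the sequence, and the corresponding element $b$.

\smallskip\noindent\textit{Step 2: suppose that $v$ is trapped. Suppose also that it is of the first kind, or that the seeds of $\cG$ have $\gcd(n,d)=1$. Then $b$ is a local slice for a kernel that meets $\cG$ and contains $\{a\in B:v(a)\le0\}$.}

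If $v$ is of the second kind and vanishes on some $f_j$, it is also of the first kind. So by Lemma \ref{small} we can choose the frame so that either $v(g)=0$, or its order contains all elements of value at most $1$. Write
$$
b=\sum_{i\ge0}b_if^i+\sum_{i>0}b_{-i}h^i,
$$
with coefficients in $K[r]$ in the first case and in $\C[g,r]$ in the second. Then $v(b)$ is the largest value of a term, and $v(f)+v(h)\ge d\ge2$.

If $v(h)>1$, then $b\in K[f]r+K[f]$. Since $b$ lies in no kernel, it is a local slice for $B\cap K[f]$. The same expansion shows that this kernel contains all elements of value at most $0$. The case $v(f)>1$ is symmetric.

Otherwise $d=2$, $v(f)=v(h)=1$, and $b$ lies in $E=K+Kf+Kr+Kh$. All elements of value at most $0$ then lie in $\C[g]$. It suffices to show that $b$ is the middle term of a presentation of $Y_g$. In case (I) this is given.

Assume (II). Since $b$ lies in no kernel, its linear part is not isotropic for the quadric $fh=P(g,r)$. So over an extension of $K$ of degree at most two there is a presentation $(f',b,h')$ by affine linear functions. Here $\{f',g,b\}=\lambda f'$, and the eigenvalues of $\{g,b,\cdot\}$ on $E$ are $0,0,\pm\lambda$.

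By Lemma \ref{contain}, $b\in O(g)$. So $\mu_g^{-1}\{g,b,\cdot\}$ preserves the $\C[g]$-lattice $E\cap O(g)$, and hence $\lambda^2\in g^2\C[g]$. Apply \eqref{jac} to an extension of a special $w$ with $w(b)\le1$. It gives $w(\lambda^2/g^2)\le0$, so $\lambda\sim g$. The eigenvectors $f',h'$ can therefore be chosen over $K$, as required.

\smallskip\noindent\textit{Step 3: conclusion.}
The last pair in the sequence does not satisfy (I). Consider the first pair $v,v'$ that does not satisfy (I). By Steps 1 and 2, $v$ is trapped of the first kind, and $b$ is a local slice for a kernel containing some $g\in\cG$ with $v(g)=0$.

Apply Step 1 to the special degree functions $w$ of (II). They are all monomial in one seed $(f,g,b+c)$, with $c\in\C$. For $w$ close to $v$ we have $w(g)<d/q$, and so
$$
w(f)+w(h)=d=n/p+n'/p.
$$
After a mutation, if necessary, Lemma \ref{coprime} applies. Thus the seeds of $\cG$ have $\gcd(n,d)=1$.

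Steps 1 and 2 now show that every term of the sequence is trapped. In particular $\frac13\deg$ is trapped, necessarily of the second kind. By Lemma \ref{small}, there is a seed whose order contains $x,y,z$, and so equals $B$. For this seed, $f$ and $r$ are algebraically independent modulo $g$. This contradicts $Q(f,r)\in gB$.
\end{proof}

Given a proper seed, let $p_0$ be the least value of $p$ obtainable by a shift $r\mapsto r+fa(f)$. Define $q_0$ symmetrically.

\begin{corollary}\label{descent}
\begin{enumerate}
\item[(a)] If $d(g)\ge2$, then $\mu_g$ has degree at most one in $g$.
\item[(b)] Every proper seed satisfies $dp_0<2n$ or $nq_0<2d$. So a shift followed by a mutation lowers $n$ or $d$.
\item[(c)] Every seed satisfies $\gcd(n,d)=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Otherwise, add a constant to $g$ so that $g\mid\mu_g$. There is no seed $(f,g,r)$, so $\{g\}$ is a trap.

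(b) Suppose that $dp_0\ge2n$ and $nq_0\ge2d$. Then $p_0q_0\ge4$. We claim that operations produce only proper seeds.

Define a \textit{step} on the side of $f$ to be a shift by $fa(f)$ followed by the mutation of $f$. Define steps on the side of $g$ symmetrically. If the claim fails, take a shortest sequence of steps that leads to a seed that is not proper. We show by induction that no step lowers $n$, $d$, $p_0$ or $q_0$, which is a contradiction. The first step does not lower $n$ or $d$, by assumption.

Consider a step on the side of $f$ with $n'=dp-n\ge n$, where $r$ and $p$ are taken after the shift. Then $n'\ge dp/2\ge p$. So a subsequent nonzero shift $r+ha(h)$ has pole order at least $n'$, except possibly when $d=2$ and $a$ is a constant $\lambda$. In this exceptional case, on the curve $Q=0$ we have
$$
r+\lambda h=(r/f)(f+\lambda r),\qquad (r+\lambda h)^2/h=(f+\lambda r)^2/f.
$$
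The pole order can drop only if $n=n'=p$, and then the first identity shows that it is at least $p_0$. Thus the step does not lower $p_0$, and it leaves $q_0$ unchanged.

If the next step is on the side of $g$, it does not lower $d$, since $n'q\ge dpq/2\ge2d$. Suppose that it is on the same side as the previous one. Its shift is nonzero, or else the two steps would cancel. Its shift is not exceptional either. Otherwise, by the identities above, the two steps would have the same effect as the single step with shift $r+f/\lambda$, up to similarity and a further shift. So the next step uses a pole order $p'\ge n'$, and $dp'-n'\ge n'$. This proves the claim.

Now consider all seeds similar to those obtained by operations from the given one. Operations keep them proper, so moves over $\C$ keep $f$ primitive. Hence they are minimal frames, at both $f$ and $g$. By Lemma \ref{similar}, the polynomials $f,g$ occurring in these seeds form a trap. This contradicts Thm \ref{notrap}.

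(c) By (b), operations lead to a seed with $\min(n,d)=1$.
\end{proof}

\section{Forms of $\bk^{[3]}$}\label{S5}

\begin{proposition}\label{plinth}
Every kernel $A$ has generators $f,g$ for which its plinth is $\mu$ or $\mu f$, with $\mu\in\C[g]$.
\end{proposition}

\begin{proof}
Let $D=\{f,g,\cdot\}$ for some generators $f,g$ of $A$, and consider the first pair in Prop.\ \ref{chain}. In case (I), $A$ contains a Danielewski polynomial, which we may take as $g$. If $d(g)\ge2$, apply Lemma \ref{prim}. If $d(g)=1$, then $D$ has a slice in $Y_g$, so the plinth lies in $\C[g]$.

In case (II), $b$ is a local slice, so the plinth divides $c=Db$. Let $\delta$ be the derivation $a\mapsto\partial(c,a)/\partial(f,g)$ of $A$. We have $\{c,a,b\}=c\,\delta(a)$. So \eqref{jac} gives $w(\delta a)\le w(a)$ for a special $w$ and all $a\in A$. Hence $\delta$ is locally finite.

If $\delta$ is locally nilpotent, then $c$ is a polynomial in a variable of $A$, by Rentschler's theorem. Otherwise, the semisimple part of $\delta$ is nonzero, annihilates $c$, and has divergence zero. Torus actions on the plane are linearizable, so in suitable generators this part is a multiple of $f\partial_f-g\partial_g$. Then $c\in\C[fg]$, and local finiteness forces $c\sim fg+\lambda$ with $\lambda\in\C$. By \ref{facts}(ii), the plinth divides $fg$.
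\end{proof}

In the next lemma, $\bk$ is a subfield of $\C$ and $B=\C\otimes_\bk B_0$. The group $\Gamma=\operatorname{Aut}(\C/\bk)$ acts on $B$. We take $\bk$ finitely generated, and we use the fact that $\Gamma$-stable subspaces are defined over $\bk$.

\begin{lemma}\label{rational}
Let $g\in B_0$ satisfy $d(g)\ge2$. If $B_0$ contains a frame at $g$, then it contains a minimal one.
\end{lemma}

\begin{proof}
Take a frame $(f,r)$ in $B_0$ with least $\deg\mu$, and suppose that it is reducible at $c$. Up to constants, $\mu$ and $P$ are defined over $\bk$. Let $\pi\in\bk[g]$ be the minimal polynomial of the root $c$ of $\mu$.

The kernel $\pp$ of the map $O/(g-c)\to B/(g-c)$ is defined over $\bk(c)$. In the notation of \ref{red}, it contains $f_1$ and $r_1-c'$, and $P(c,r)=(r-c')^d$. If $\pp$ is maximal, then $r$ is constant modulo $\pp$.

Otherwise, $\pp$ defines the line that is the whole zero set of $f_1$. This line determines $f_1\in O/(g-c)$ up to a scalar. So the kernel $\C[f_1]$ and its irreducible derivation are defined over $\bk(c)$. By \ref{dan}, moves over $\bk(c)$ arrange that $f\in\pp$. Lift these moves to $\bk[g]$. Then again $r$ is constant modulo $\pp$.

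In both cases, $r-e\in\pi B_0$ for some $e\in\bk[g]$. The primitive part of $f$, together with $(r-e)/\pi$, is a frame in $B_0$ with multiplier $\pm\mu/\pi$. This is a contradiction.
\end{proof}

\begin{theorem}\label{mainthm}
Let $\bk$ be a field of characteristic zero, and let $B_0$ be a form of $\bk^{[3]}$. If $B_0$ is not rigid, then $B_0\cong\bk^{[3]}$.
\end{theorem}

\begin{proof}
The form and a nonzero locally nilpotent derivation descend to a finitely generated field. So we may assume that $\bk\subset\C$ is finitely generated and that $B=\C\otimes_\bk B_0$. By \cite[Thm~3 and Prop.~2.8]{DK09}, it suffices to find $a\in B_0$ such that
\begin{equation}\label{goal}
\C(a)\otimes_{\C[a]}B=\C(a)^{[2]}.
\end{equation}
Let $A\subset B$ be the kernel of the extended derivation, and choose $f,g,\mu$ as in Prop.\ \ref{plinth}. The group $\Gamma$ preserves $A$ and permutes the components of the curve defined by the plinth.

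If the plinth is constant, then $B_0=(A\cap B_0)^{[1]}$, and $A\cap B_0\cong\bk^{[2]}$ by \cite{Kam75}. If the curve is a nonempty union of parallel lines, say lines $g=c$, then $\C+\C g$ is $\Gamma$-stable. We may then take $g\in B_0$, and $a=g$ satisfies \eqref{goal}.

It remains to treat a plinth $\mu f$ with $\mu$ nonconstant. Here $d(g)\ge2$. If $\Gamma$ moved the line $f=0$, the curve would consist of two lines interchanged by $\Gamma$. We would get a seed with $n=d\ge2$, contrary to Cor.\ \ref{descent}(c). So $\C f$ and $\C+\C g$ are stable, and we may take $f,g\in B_0$. The space of those $r$ for which $\{f,g,r\}\in\C\mu f$ is stable as well. Hence $B_0$ contains a frame at $g$.

By Lemma \ref{rational} and Cor.\ \ref{descent}(a), $B_0$ contains a frame $(f,r)$ at $g$ whose multiplier has degree at most one. If the multiplier is constant, then $B_f=\C[f^{\pm1},g,r]$, and $a=f$ satisfies \eqref{goal}. Otherwise, adding elements of $\bk$ to $g$ and $r$ gives a seed in $B_0$.

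Among the seeds in $B_0$, choose one with least $n+d$. Suppose that it is proper. By Cor.\ \ref{descent}(b), we may assume that $dp_0<2n$. The value $p_0$ is attained by a shift over $\bk$. Indeed, as long as $p>p_0$, we have $n\mid p$, and subtracting $\lambda f^{p/n}$ from $r$ lowers $p$. Here $\lambda$ is the value of $r/f^{p/n}$ at the unique place at infinity of $Q=0$, so $\lambda\in\bk$. A mutation now gives a seed in $B_0$ with smaller $n+d$, a contradiction.

So $n=1$ or $d=1$, and $a=f$ or $a=g$ satisfies \eqref{goal}.
\end{proof}

\begin{corollary}
For a form $B_0$ of $\bk^{[3]}$ in characteristic zero, the following are equivalent:
\begin{enumerate}
\item[(a)] $B_0$ is trivial;
\item[(b)] some connected algebraic $\bk$-group acts nontrivially on $\Spec B_0$;
\item[(c)] $B_0^{[1]}\cong\bk^{[4]}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (a) implies (b) and (c).

In (b), we may assume that the action is effective, so that the group is linear. If it is reductive, apply \cite[Thm~C]{KoR13}. Otherwise it contains $\mathbb G_a$, and Thm \ref{mainthm} applies.

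If $B_0$ is rigid, every locally nilpotent derivation of $B_0^{[1]}$ annihilates $B_0$ \cite[Thm~3.1]{CM08}. So (c) implies that $B_0$ is not rigid, and Thm \ref{mainthm} applies again.
\end{proof}

\begin{corollary}
Let $X\to S$ be a dominant affine morphism of complex varieties whose general fibres are isomorphic to $\mathbb A^3$. Suppose that $X$ has a nontrivial $\mathbb G_a$-action preserving each fibre. Then $X\to S$ is a trivial $\mathbb A^3$-bundle over a dense Zariski open subset of $S$.
\end{corollary}

\begin{proof}
By the generic equivalence theorem \cite{KrR14}, the generic fibre is a form of $\mathbb A^3$ over $\C(S)$. It is not rigid, so it is trivial. The trivialization spreads out to an open subset of $S$.
\end{proof}

\end{document}
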